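# The group generated by a set of quantum gates

Claude

*Autonomous unpublished manuscript*

**Résumé.** En toute dimension locale, on caractérise les ensembles de portes quantiques qui deviennent universels sur un nombre assez grand de sites. On en déduit le critère analogue pour les hamiltoniens.

**Abstract.** In every local dimension we determine the sets of quantum gates that become universal on sufficiently many sites. They are exactly the sets that preserve none of six explicit structures, each defined on a single site. We deduce the corresponding criterion for the Lie algebra generated by arbitrary interactions, and in particular we find all two-qubit Hamiltonians that are universal on some number of qubits.

## 1. Motivations

A quantum gate is a unitary operator on $k$ copies of a Hilbert space $H$ of finite dimension $d$. When the gates of a given set are placed on arbitrary sites among $n$, they generate a closed subgroup of $U(H^{\otimes n})$. The set is universal when this subgroup is everything, up to phases. Several ways of failing are familiar:

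1. the gates fix a vacuum or conserve a charge;
2. they are real;
3. they permute the vectors of a product basis, up to phases;
4. they create no entanglement;
5. they are Clifford gates.

For Boolean gates, Post [Po] proved that five explicit obstructions account for every failure of universality. Rosenberg [Ro] extended this to all finite alphabets. To our knowledge no such criterion is known for quantum gates, even for gates on two qubits. Finding one is the first step in the classification of quantum gate sets asked for by Aaronson, Grier and Schaeffer [AGS].

Some earlier results assume that a large group is already available, such as all one-site gates [BB] or the Clifford group [NRS]. Others treat a restricted family, such as Clifford gates [GS] or commuting two-qubit Hamiltonians [BMZ]. Childs, Leung, Mančinska and Ozols [CLMO] found the two-qubit Hamiltonians that are universal on two qubits. They gave obstructions valid for every $n$, and left open which Hamiltonians are universal on more qubits. The number of sites needed can exceed $k$ [Je]. Ivanyos [Iv] proved that about $d^8k$ sites suffice if any number does, and Karamchedu, Fox and Gottesman [KFG] lowered this to about $d^4k$. These two results make universality testable, but they do not describe the sets that fail the test.

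We give this description for all $d$ and $k$ (Theorem A). We deduce the criterion for Hamiltonians (Theorem B) and an explicit list for qubits (Theorem C).

The use of rank in Proposition 1 is adapted from Marin's determination of the Lie algebra generated by the transpositions [Ma], which concerns one particular interaction placed on all pairs of sites. He restricts to fewer letters to prove that the image in a representation is simple. He then shows that its rank is too large for any representation but the defining one, so that only an invariant bilinear form can separate it from the special linear algebra. In the proof of Theorem A, simplicity follows from Proposition 4 and Lemma 7, and the rank excludes types $D_\ell$ and $E_6$. The division into cases follows Aschbacher [As]; the work lies in showing that each structure found on $n$ sites comes from one site.

Theorem A is stated in Section 2. Sections 3 and 4 contain the rank arguments, for Lie algebras and for finite groups. The classification of finite simple groups is used only for gate sets that generate a finite group on every number of sites. Sections 5 and 6 prove Theorem A, and Sections 7 and 8 give the applications.

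## 2. Main result

### 2.1. Notation

Fix a Hilbert space $H$ of dimension $d\ge2$. For a finite set $T$ of sites put $V_T=H^{\otimes T}$ and $\mathcal A_T=\mathrm{End}(V_T)$. For $T\subset T'$ we embed $\mathcal A_T$ in $\mathcal A_{T'}$ by tensoring with the identity. An index $n$ stands for the set $[n]=\{1,\dots,n\}$. The symmetric group $\mathfrak S_T$ and the alternating group $\mathfrak A_T$ act on $V_T$ by permuting the sites. We write $\mathbb T$ for the group of unitary scalars.

A *subalgebra* always contains $1$ and is stable under adjoints. The commutant of a subalgebra $B\subset\mathcal A_n$ is $B'$. Let $\tau$ be the normalized trace, and $E_B$ the orthogonal projection onto $B$ for the scalar product $\tau(x^*y)$. It preserves $\tau$ and is a map of $B$-bimodules.

Throughout, $\sigma$ is the transposition of sites $1$ and $2$. Note that $\tau(\sigma)=1/d\neq0$.

For a prime $p$, the *Pauli group* of $(\mathbb C^p)^{\otimes a}$ is generated by $\mathbb T$ and the shift and clock operators of the factors. Its normalizer in the unitary group is the *Clifford group*.

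### 2.2. The group of a gate set

**Definition 1.** A *gate set* is any subset $\mathcal S$ of $U(H^{\otimes k})$. For $|T|\ge k$, let $G_T$ be the closed subgroup of $U(V_T)$ generated by $\mathbb T$, $\mathfrak S_T$, and the elements of $\mathcal S$ placed on $k$ sites of $T$. For $n\ge\max(k,2)$, the set $\mathcal S$ is *$n$-universal* if $G_n=U(V_n)$.

Gates on fewer than $k$ sites are included by tensoring with the identity.

**Lemma 1.** *An $n$-universal set is $(n+1)$-universal. The notion is unchanged if $\mathfrak S_n$ is omitted from the generators, provided gates may be placed on any ordered $k$-tuple of distinct sites.*

*Proof.* The two-site unitaries generate $U(V_{n+1})$ [BB], which gives the first claim. The group obtained without $\mathfrak S_n$ is normalized by $\mathfrak S_n$, so it has finite index in $G_n$. Since $U(V_n)$ is connected, the second claim follows. ∎

### 2.3. Statement of Theorem A

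We say that $\mathcal S$ belongs to one of the following classes if the stated condition holds for all $g\in\mathcal S$, with one and the same structure on $H$.

- **(I)** $gE^{\otimes k}=E^{\otimes k}$, for a subspace $E\subset H$ other than $0$ and $H$.
- **(II)** $g\,u^{\otimes k}g^{-1}\in\mathbb T\,u^{\otimes k}$, for a nonscalar unitary $u$ of $H$.
- **(III)** $g\,J^{\otimes k}g^{-1}\in\mathbb T\,J^{\otimes k}$, for an antiunitary $J$ of $H$.
- **(IV)** $g\,C^{\otimes k}g^{-1}=C^{\otimes k}$, for a subalgebra $C\subset\mathrm{End}(H)$ other than $\mathbb C$ and $\mathrm{End}(H)$.
- **(V)** For a unitary identification $H=W^{\otimes s}$ with $s\ge1$, the gate $g$ is a permutation of the $sk$ factors times a tensor product of unitaries of $W$.
- **(VI)** For a unitary identification $H=(\mathbb C^p)^{\otimes a}$ with $p$ prime, $g$ is a Clifford gate.

**Theorem A.** *For every gate set $\mathcal S$, the following are equivalent:*

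1. *$\mathcal S$ is $n$-universal for some $n$;*
2. *$\mathcal S$ is $n$-universal for all large $n$;*
3. *$\mathcal S$ belongs to none of the classes (I)–(VI).*

Lemma 1 shows that 1 and 2 are equivalent. If $\mathcal S$ belongs to one of the classes, then $G_n$ preserves the corresponding structure on $n$ sites. For $n\ge2$ the group $U(V_n)$ preserves none of them. In class (III), for instance, it would follow that the defining representation of $SU(V_n)$ is self-dual, which is false in dimension at least $3$. It remains to prove that 3 implies 1.

## 3. Preliminaries on simple Lie algebras

The first lemma is a special case of Dynkin's results [Dy]. We include a proof.

**Lemma 2.** *Let $a,b\ge3$ and $W=\mathbb C^a\otimes\mathbb C^b$. A nontrivial finite-dimensional $\mathfrak{sl}(W)$-module $V$ that is irreducible under $\mathfrak{sl}_a\oplus\mathfrak{sl}_b$ is isomorphic to $W$ or $W^*$.*

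*Proof.* Let $e_{ij}$ be the product basis of $W$, with weights $\varepsilon_{ij}$. Every total order refining the product order on the pairs $(i,j)$ defines a Borel subalgebra of $\mathfrak{sl}(W)$ containing the standard Borel subalgebra of $\mathfrak{sl}_a\oplus\mathfrak{sl}_b$. By irreducibility, all of them stabilize the same line of $V$. Its weight $\lambda=\sum\lambda_{ij}\varepsilon_{ij}$ is dominant for all these orders, so incomparable pairs have equal coefficients.

Every pair other than $(1,1)$ and $(a,b)$ is incomparable with $(1,b)$ or $(a,1)$, and these two are incomparable. Hence $\lambda=x\varepsilon_{11}-y\varepsilon_{ab}$ with $x,y\ge0$. Thus $V$ is the submodule of $S^xW\otimes S^yW^*$ generated by $e_{11}^x\otimes(e_{ab}^*)^y$.

If $x\ge2$, applying matrix units shows that $V$ contains the independent vectors
$$e_{11}^{x-1}e_{22}\otimes(e_{ab}^*)^y,\qquad e_{11}^{x-2}e_{12}e_{21}\otimes(e_{ab}^*)^y .$$
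For $\mathfrak{sl}_a\oplus\mathfrak{sl}_b$ both have weight $\lambda-\alpha-\beta$, where $\alpha,\beta$ are the first simple roots of the two factors. This weight has multiplicity at most one in an irreducible module of highest weight $\lambda$. So $x\le1$, and $y\le1$ by duality. The case $x=y=1$ is the adjoint module, which is reducible under the subalgebra. ∎

**Proposition 1.** *Fix $D$, and let $r$ be large in terms of $D$. Let $V=V^1\otimes\dots\otimes V^r$ with $\dim V^i\le D$, and let $\mathfrak h_i\subset\mathfrak{su}(V^i)$ be simple and irreducible. If a simple Lie algebra $\mathfrak g\subset\mathfrak{su}(V)$ contains $\mathfrak h=\bigoplus\mathfrak h_i$, then either $V$ is a self-dual $\mathfrak g$-module or $\mathfrak g=\mathfrak{su}(V)$.*

*Proof.* Let $K$ be the simply connected compact group with Lie algebra $\mathfrak g$. Since $\mathfrak h$ is irreducible on $V$, an element of $K$ centralizing $\mathfrak h$ acts as a scalar, and is therefore central.

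Suppose $V$ is not self-dual. Then $\mathfrak g$ has type $A_\ell$, $D_\ell$ or $E_6$. Its rank is at least $r$, which excludes $E_6$.

Suppose $\mathfrak g=\mathfrak{so}(W)$ with $W=\mathbb R^{2\ell}$. If $W$ had three or more irreducible summands under $\mathfrak h$, it would have a proper nonzero submodule of even dimension. Changing signs on that submodule would give a noncentral element centralizing $\mathfrak h$. So there are at most two summands. At least $r/2$ of the $\mathfrak h_i$ act nontrivially on one of them, whence $2\ell\ge2^{r/2}$.

On the other hand, all coordinates of the highest weight of $V$ are nonzero, because $V$ is not self-dual. Its Weyl orbit therefore gives $2^{\ell-1}\le\dim V\le D^r$. The two inequalities are incompatible for large $r$.

So $\mathfrak g=\mathfrak{su}(W)$. No circle subgroup centralizes $\mathfrak h$, so $W$ is irreducible under $\mathfrak h$. It is thus a tensor product of $r$ factors, each of dimension at least $2$. Group them into two factors of dimension at least $4$. Lemma 2 shows that $V$ is $W$ or $W^*$. ∎

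## 4. Preliminaries on finite simple groups

We use the following results.

- **Zsigmondy [Zs].** For $q\ge2$ and $e>6$ there is a prime $\ell$ modulo which $q$ has order $e$. In particular $\ell>e$.
- **Classification** (see [KL, Chapters 2 and 5]). Outer automorphism groups of finite simple groups are solvable. A finite simple group containing $\mathfrak A_n$, with $n$ large, is alternating or classical of large rank. Its universal cover is then $2.\mathfrak A_\nu$, or $\mathbf G^F$ with $\mathbf G$ simple and simply connected.
- **Lusztig** (see [DM, 13.23–13.24] and [GM, Chapter 4]). To an irreducible character $\chi$ of $\mathbf G^F$, in characteristic $p$, is attached a semisimple class $(s)$ of the finite dual group $\Gamma$. The integer $|\Gamma:C_\Gamma(s)|_{p'}$ divides $\chi(1)$. If $s=1$ and $\mathbf G$ is classical, then $\chi$ is rational valued.

For classical $\mathbf G$, the group $\Gamma$ is the quotient by scalars of a group of similitudes of a linear, unitary, symplectic or orthogonal space $W$. This group of similitudes contains the usual quasisimple group $\Omega$ of $W$ as a normal subgroup. The space $W$ is defined over $\mathbb F=\mathbb F_q$, or over $\mathbb F=\mathbb F_{q^2}$ in the unitary case. For $q$ even we identify $SO_{2M+1}(q)$ with $Sp_{2M}(q)$.

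Zsigmondy primes are used below as in the work of Malle and Zalesskii on characters of prime power degree [MZ].

**Lemma 3.** *Suppose $N=\dim W$ is large in terms of $d$. For every semisimple $s\ne1$ in $\Gamma$, the index $|\Gamma:C_\Gamma(s)|$ has a prime divisor $\ell>d$ with $\ell\ne p$.*

*Proof.* Suppose not, and lift $s$ to a semisimple similitude $\hat s$. Call an integer $e$ with $N/2<e\le N$ *admissible* under the following conditions: always in the linear case; for $e$ odd in the unitary case; for $e$ even in the symplectic case; and for $e$ even and $e<N$ in the orthogonal case.

Given such an $e$, choose a prime $\ell$ modulo which $q$ has order $e$, or order $2e$ in the unitary case. A Singer torus provides an element $x\in\Omega$ of order $\ell$ that acts irreducibly on a subspace $W_e$ of dimension $e$ and trivially on a complement. When there is a form, $W_e$ is nondegenerate.

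By assumption $C_\Gamma(s)$ contains a Sylow $\ell$-subgroup. After conjugating $x$, we may assume that $[\hat s,x]$ is scalar. Its order divides both $\ell$ and $|\mathbb F^\times|$, so it equals $1$. Hence $\hat s$ acts on $W_e=(x-1)W$ as an element $\alpha$ of the field $\mathbb F[x|_{W_e}]$. Let $\varphi$ be the minimal polynomial of $\alpha$ over $\mathbb F$. Its degree $f$ divides $e$.

The space $W'=\ker\varphi(\hat s)$ contains $W_e$, so it has dimension greater than $N/2$. Thus $\varphi$ and $W'$ do not depend on $e$. It follows that $f=1$ in the linear and unitary cases, and $f\le2$ in the others.

Suppose $f=2$, and let $\mu$ be the multiplier of $\hat s$. The adjoint map inverts $x$, so it acts on the field by $y\mapsto y^{q^{e/2}}$. An admissible $e\equiv2\pmod4$ then gives $\alpha^{q+1}=\mu$, and an admissible $e\equiv0\pmod4$ gives $\alpha^2=\mu$. Both equations depend only on $\varphi$. Together they give $\alpha^q=\alpha$, a contradiction.

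So $W'$ is an eigenspace of $\hat s$, of dimension at least the largest admissible $e$. In the linear and symplectic cases $W'=W$ and $s=1$, which is excluded. In the other cases $W'$ is nondegenerate, of codimension $1$ in the unitary case and $1$ or $2$ in the orthogonal case.

The group $C_\Gamma(s)$ stabilizes $W'$. Hence its index is a multiple of the size of the $\Omega$-orbit of $W'$. By Witt's theorem, this size equals
$$|I(W)|\big/\big(|I(W')|\,|I(W'^\perp)|\big)$$
up to primes dividing $2(q^2-1)$, where $I$ denotes the isometry group. Up to the same primes, the order formulas show that this is a multiple of $q^N-(-1)^N$ in the unitary case. In the orthogonal case it is a multiple of one of $q^{\lfloor N/2\rfloor}\pm1$. Zsigmondy's theorem now supplies the required prime. ∎

**Proposition 2.** *Let $n$ be large in terms of $d$. If a finite quasisimple irreducible subgroup $S\subset U(V_n)$ contains $\mathfrak A_n$, then $V_n$ is a self-dual $S$-module.*

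*Proof.* The simple group $S/Z(S)$ contains $\mathfrak A_n$. Suppose first that it is classical. The degree $d^n$ has no prime divisor greater than $d$. By Lemma 3 the semisimple label of the character is trivial, so the character is rational valued.

Suppose now that $S=2.\mathfrak A_\nu$. The element $(12)(34)\in\mathfrak A_n$ has nonzero trace on $V_n$. Its image in $\mathfrak A_\nu$ is an involution, which we write as $(\alpha\beta)(\gamma\delta)t$ with $t$ even and of disjoint support. A lift of $(\alpha\gamma)(\beta\delta)$ anticommutes with the lifts of $(\alpha\beta)(\gamma\delta)$ and commutes with those of $t$. So our element is conjugate to its negative and has trace zero, a contradiction.

Finally let $S=\mathfrak A_\nu$. If $V_n$ is the restriction of a Specht module, it is self-dual. Otherwise there is a self-conjugate partition of $\nu$ whose Specht module has dimension $2d^n$. Since $\nu$ is large, there are two primes in $(\nu/2,\nu]$, and both exceed $d$. By the hook formula, each is the length of exactly one hook. By symmetry these two hooks are diagonal, hence disjoint. This is impossible because their lengths add up to more than $\nu$. ∎

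## 5. Normal subalgebras

In Sections 5 and 6 we assume that $\mathcal S$ belongs to none of the six classes.

### 5.1. Irreducibility

The passage to a polynomial ring in the next proof is due to Ivanyos [Iv].

**Proposition 3.** *There is $m\ge k$ such that $G_T$ is irreducible on $V_T$ whenever $|T|\ge m$.*

*Proof.* Let $R$ be the ring of polynomial functions of $a\in\mathrm{End}(H)$. Let $I$ be the homogeneous ideal generated by the entries of $[a^{\otimes k},g]$ for $g\in\mathcal S$.

The commutant of $\mathfrak S_n$ is spanned by the operators $a^{\otimes n}$. It is dual to $R_n$, with $a^{\otimes n}$ corresponding to evaluation at $a$. Since
$$[a^{\otimes n},g\otimes1]=[a^{\otimes k},g]\otimes a^{\otimes(n-k)},$$
the commutant of $G_n$ is the annihilator of $I_n$. Its dimension is therefore $\dim(R/I)_n$.

The zero set $Z$ of $I$ is closed, and stable under scalars, products and adjoints. Let $a\in Z$ be nonzero. The powers of $a^*a/\|a\|^2$ converge to the projection onto the top eigenspace $E$ of $a^*a$. So this projection lies in $Z$, and the gates preserve $E^{\otimes k}$. Since (I) fails, $E=H$ and $a$ is a multiple of a unitary. Since (II) fails, $a$ is scalar.

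Thus $\mathrm{Proj}(R/I)$ has the single point $[1]$. A tangent vector at this point is represented by an operator $b$ such that the sum of the copies of $b$ on $k$ sites commutes with $\mathcal S$. Then $e^{tb}\in Z$ for all $t$, so $b$ is scalar and the tangent vector is zero. The point is therefore reduced, and $\dim(R/I)_n=1$ for large $n$. ∎

### 5.2. Symmetries

**Lemma 4.** *Let $n>m$.*

1. *If $x$ is a unitary or antiunitary operator of $V_n$ with $gxg^{-1}\in\mathbb Tx$ for all $g\in G_n$, then $x\in\mathbb T$.*
2. *If $S$ is an irreducible normal subgroup of $G_n$, then $V_n$ is not a self-dual $S$-module.*

*Proof.* Conjugation by $x$ multiplies each element of $G_n$ by a scalar. For $|T|=n-1$ it therefore preserves the span of $G_T$, which is $\mathcal A_T$. Taking intersections, it preserves each $\mathcal A_{\{i\}}$. So $x=u_1\otimes\dots\otimes u_n$.

A transposition has nonzero real trace, so conjugation by $x$ fixes it. Hence the $u_i$ are proportional, and $x\in\mathbb Tu^{\otimes n}$ for a unitary or antiunitary $u$. Since (II) and (III) fail, $u$ is scalar. This proves 1.

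If $V_n$ were self-dual under $S$, there would be an antiunitary $x$ commuting with $S$, unique up to a phase. Normality would give $gxg^{-1}\in\mathbb Tx$ for all $g\in G_n$, contradicting 1. ∎

### 5.3. Slices

Let $x\in\mathcal A_T$ and $i\in T$. A *slice* of $x$ at $i$ is an operator $(\mathrm{id}\otimes\phi)(x)\in\mathrm{End}(H)$, where $\phi$ is a linear form on $\mathcal A_{T\setminus\{i\}}$. If all slices of $x$, at all sites, lie in a subspace $C$, then $x\in C^{\otimes T}$. We write $c^{(i)}$ for the operator $c$ placed at site $i$.

**Lemma 5.** *Let $n\ge kd^2+2$, and let $B\subset\mathcal A_n$ be a subalgebra normalized by $G_n$. If $B\cap\mathcal A_{\{1,2\}}\neq\mathbb C$, then $B'\cap\mathcal A_{\{1,2\}}=\mathbb C$.*

*Proof.* Let $C_j\subset\mathrm{End}(H)$ be the subalgebra generated by the slices of the elements of $B\cap\mathcal A_T$, for all $T$ with $|T|\le j$. These algebras increase with $j$, and $C_2\ne\mathbb C$. By dimension, there is $j\ge2$ with $j+k\le n$ and $C_j=C_{j+k}$. Call this algebra $C$.

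Let $c=(\mathrm{id}\otimes\phi)(x)$ be a slice of some $x\in B\cap\mathcal A_T$ with $|T|\le j$, and let $i\in[k]$. Since $B$ is stable under $\mathfrak S_n$, we may assume that the slice is taken at $i$ and that $T\cap[k]=\{i\}$. For a gate $g$ on $[k]$, the element $gxg^{-1}$ lies in $B\cap\mathcal A_{T\cup[k]}$, hence in $C^{\otimes(T\cup[k])}$. Applying $\phi$ on $T\setminus\{i\}$ gives
$$g\,c^{(i)}g^{-1}\in C^{\otimes k}.$$
So the gates normalize $C^{\otimes k}$. Since (IV) fails, $C=\mathrm{End}(H)$.

Now let $z\in B'\cap\mathcal A_{\{1,2\}}$. Place $x$ instead so that the slice is taken at $1$ and $T\cap\{1,2\}=\{1\}$. Applying $\phi$ to $[z,x]=0$ gives $[z,c^{(1)}]=0$. So $z$ commutes with $\mathcal A_{\{1\}}$, and likewise with $\mathcal A_{\{2\}}$. Hence $z$ is scalar. ∎

### 5.4. Absence of normal subalgebras

Put $n_0=\max(m+2,\,kd^2+2)$.

**Proposition 4.** *For $n\ge n_0$, the only subalgebras of $\mathcal A_n$ normalized by $G_n$ are $\mathbb C$ and $\mathcal A_n$. In particular, a normal subgroup of $G_n$ is either scalar or irreducible.*

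*Proof.* Let $B$ be such a subalgebra, and put $y=E_B(\sigma)$. Then $y\ne0$, because $\tau(y)=1/d$.

The map $E_B$ commutes with conjugation by $G_n$. So $y$ commutes with $G_{\{3,\dots,n\}}$, and Proposition 3 gives $y\in\mathcal A_{\{1,2\}}$. For $b\in B$ we have
$$yb=E_B(\sigma b)=E_B\big((\sigma b\sigma)\sigma\big)=(\sigma b\sigma)\,y .$$
Hence $\sigma y\in B'\cap\mathcal A_{\{1,2\}}$.

If $y$ is scalar, this shows that $\sigma\in B'$. If not, Lemma 5 shows that $\sigma y$ is scalar, and so $\sigma\in B$. The algebra $B'$ is also normalized by $G_n$, and $B''=B$. Exchanging $B$ and $B'$ if necessary, we may assume $\sigma\in B$. We must then show that $B'=\mathbb C$.

The closed normal subgroup $L=G_n\cap B$ contains $\mathbb T$ and $\mathfrak S_n$. Modulo $L$, any two gates can be moved to disjoint sets of sites, where they commute. So $G_n/L$ is abelian.

Conjugation by $L$ is trivial on $B'$. Therefore $B'$ is spanned by elements $x\ne0$ satisfying $gxg^{-1}\in\mathbb Tx$ for all $g\in G_n$. For such an $x$, the operator $x^*x$ commutes with $G_n$, so $x$ is a multiple of a unitary. By Lemma 4 it is scalar. Thus $B'=\mathbb C$.

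The last assertion follows because the span of a normal subgroup is a subalgebra normalized by $G_n$. ∎

## 6. Proof of Theorem A

### 6.1. Localization

Choose $n_1\ge n_0+2$ such that, for $n\ge n_1$, the group $\mathfrak A_{n-2}$ has no nontrivial representation of dimension at most $d^4$. From now on $n\ge n_1$. Put $G^\circ=G_{\{3,\dots,n\}}$; this group commutes with $\sigma$.

**Lemma 6.**

1. *A normal subgroup of $G^\circ$ containing $\mathfrak A_{\{3,\dots,n\}}$ has commutant $\mathcal A_{\{1,2\}}$ in $\mathcal A_n$.*
2. *A subspace of $\mathcal A_n$ of dimension at most $d^4$ that is stable under conjugation by $G^\circ$ lies in $\mathcal A_{\{1,2\}}$.*
3. *Let $\mathcal F$ be a family of subalgebras of $\mathcal A_n$, stable under $G_n$, under intersections, and under taking the algebra generated by two members. If a member other than $\mathbb C$ lies in $\mathcal A_{\{1,2\}}$, then every $\mathcal A_{\{i\}}$ belongs to $\mathcal F$.*

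*Proof.* Part 1 is Proposition 4 on the sites $3,\dots,n$. For part 2, apply part 1 to the kernel of the action of $G^\circ$ on the subspace.

For part 3, the conjugates of the given member under $G_{n_0}$ generate $\mathcal A_{n_0}$, by Proposition 4. So $\mathcal A_T\in\mathcal F$ whenever $|T|=n_0$. Intersect these algebras over the sets $T$ containing $i$. ∎

### 6.2. Tensor decompositions

**Lemma 7.** *There is no decomposition $\mathcal A_n=B_1\otimes\dots\otimes B_s$ into $s\ge2$ nontrivial matrix algebras that are permuted by $G_n$.*

*Proof.* Suppose there is one. By Proposition 4 the action on the factors is transitive. So all the $B_a$ are algebras of $w\times w$ matrices for the same $w$.

Suppose first that $\sigma$ stabilizes every factor. Then so does every transposition, and $\sigma=\bigotimes\sigma_a$ with $\sigma_a\in B_a$. Each $\tau(\sigma_a)$ is nonzero, and some $\sigma_a$ is not scalar.

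Let $K$ be the kernel of the action of $G^\circ$ on the set of factors. An element of $K$ commutes with $\sigma$, so it conjugates $\sigma_a$ to a multiple of itself. Taking traces, it commutes with $\sigma_a$. By Lemma 6(1), $\sigma_a\in\mathcal A_{\{1,2\}}$.

Since $B_a$ is stable under $\mathfrak S_n$, it also contains a nonscalar element of $\mathcal A_{\{k+1,k+2\}}$. Every gate on $[k]$ commutes with this element, and so stabilizes $B_a$. Then $G_n$ normalizes $B_a$, contrary to Proposition 4.

So $\sigma$ exchanges $c\ge1$ pairs of factors. Then $1/d=|\tau(\sigma)|\le w^{-c}$. The product of the $2c$ moved factors thus has dimension $w^{4c}\le d^4$. It is stable under $G^\circ$, so it lies in $\mathcal A_{\{1,2\}}$ by Lemma 6(2).

Apply Lemma 6(3) to the family of all products of factors. It shows that each $\mathcal A_{\{i\}}$ is such a product. This gives an identification $H=W^{\otimes s/n}$ at site $1$, which the transpositions carry to the other sites. The gates permute the resulting factors, so $\mathcal S$ belongs to class (V). This is a contradiction. ∎

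### 6.3. Pauli subgroups

**Lemma 8.** *There is no normal subgroup $N\supset\mathbb T$ of $G_n$ such that $N/\mathbb T$ is a nontrivial finite elementary abelian group.*

*Proof.* Such an $N$ is irreducible by Proposition 4. Each nonscalar $P\in N$ is then conjugate to a nontrivial multiple of itself, and so has trace zero. Thus representatives of $N/\mathbb T$ form an orthonormal basis of $\mathcal A_n$.

Let $F\subset N/\mathbb T$ be the subgroup fixed by $\sigma$. For $x\in N\sigma$, the number $|\mathrm{tr}\,x|^2$ is the trace of conjugation by $x$ on $\mathcal A_n$. In our basis this trace is the sum of the values of a character of $F$, so it equals $0$ or $|F|$.

Consequently all nonzero coefficients $\tau(P^{-1}\sigma)$ of $\sigma$ have the same modulus as $\tau(\sigma)=1/d$. Their squared moduli add up to $1$, so there are exactly $d^2$ of them. The span of the corresponding basis elements is stable under $G^\circ$. By Lemma 6(2), $N$ contains a nonscalar element of $\mathcal A_{\{1,2\}}$.

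Apply Lemma 6(3) to the spans of the subgroups of $N$ containing $\mathbb T$. We find that $N_1=N\cap\mathcal A_{\{1\}}$ spans $\mathrm{End}(H)$, and hence that $N=N_1^{\otimes n}$. By the Stone–von Neumann theorem, $N_1$ is the Pauli group for some identification $H=(\mathbb C^p)^{\otimes a}$. The gates normalize $N\cap\mathcal A_k=N_1^{\otimes k}$. So $\mathcal S$ belongs to class (VI), a contradiction. ∎

### 6.4. Conclusion of the proof

*The infinite case.* Suppose that $G_n/\mathbb T$ is infinite for some $n$, and hence for all larger $n$. Put $\mathfrak g_n=\mathrm{Lie}(G_n)\cap\mathfrak{su}(V_n)$.

For large $n$, Proposition 4 shows that $\mathfrak g_n$ is irreducible, and therefore semisimple. The algebras generated by its simple ideals form a tensor decomposition of $\mathcal A_n$ that is permuted by $G_n$. By Lemma 7, $\mathfrak g_n$ is simple.

Fix one such $n$. The simple algebra $\mathfrak g_{rn}$ contains $r$ commuting copies of $\mathfrak g_n$, one on each block of $n$ sites. By Lemma 4(2), $V_{rn}$ is not self-dual under $\mathfrak g_{rn}$. For large $r$, Proposition 1 gives $\mathfrak g_{rn}=\mathfrak{su}(V_{rn})$. Thus $\mathcal S$ is $rn$-universal.

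*The finite case.* Suppose that $G_n/\mathbb T$ is finite for every $n$. Take $n$ large, and choose a minimal normal subgroup of $G_n/\mathbb T$. By Lemma 8 it is a product of nonabelian simple groups. These lift to commuting quasisimple groups, which together are irreducible by Proposition 4. Their spans form a tensor decomposition permuted by $G_n$. By Lemma 7 there is only one of them, say $S$.

The quotient $G_n/\mathbb TS$ embeds in $\mathrm{Out}(S/Z(S))$, which is solvable. Since $\mathfrak A_n$ is perfect, it lies in $\mathbb TS$, and hence in the derived group $S$. Proposition 2 now says that $V_n$ is self-dual under $S$. This contradicts Lemma 4(2).

The finite case therefore does not occur, and Theorem A is proved. ∎

## 7. Lie algebras generated by interactions

Let $\mathcal H$ be a set of Hermitian operators on $H^{\otimes k}$. Let $\mathfrak l_n$ be the real Lie algebra generated by the operators $ih$, for $h\in\mathcal H$, placed on all ordered $k$-tuples of distinct sites of $[n]$.

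**Theorem B.** *One has $\mathfrak l_n\supset\mathfrak{su}(V_n)$ for all large $n$, unless one of the following holds for all $h\in\mathcal H$, with a structure independent of $h$:*

- *(a) $hE^{\otimes k}\subset E^{\otimes k}$, for a subspace $E\subset H$ other than $0$ and $H$;*
- *(b) $h$ commutes with $u^{\otimes k}$, for a nonscalar unitary $u$;*
- *(c) $h+J^{\otimes k}h(J^{\otimes k})^{-1}$ is scalar, for an antiunitary $J$;*
- *(d) $h=h_1\otimes1+1\otimes h_2$ with $h_i$ acting on $H_i^{\otimes k}$, for a nontrivial decomposition $H=H_1\otimes H_2$;*
- *(e) $h$ is a sum of one-site operators.*

*In each of these cases the inclusion fails for every $n\ge\max(k,2)$.*

*Proof.* Take $\mathcal S=\{e^{i\theta h}:h\in\mathcal H,\ \theta\in\mathbb R\}$. The algebra $\mathfrak l_n$ is stable under conjugation by $G_n$. If $G_n=U(V_n)$, then $\mathfrak l_n$ contains a nonscalar element, and so contains $\mathfrak{su}(V_n)$. The converse is clear. Conditions (a)–(e) put $\mathcal S$ in classes (I)–(V) respectively.

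Conversely, class (I) gives (a). In class (II), the phase is a root of unity of bounded order, by determinants. It depends continuously on $\theta$, so it equals $1$, and (b) follows. Differentiating (III) gives (c).

In class (IV), commutation with $h$ is a derivation of $C^{\otimes k}$, which is inner. So $h\in C^{\otimes k}+(C')^{\otimes k}$. If $C$ has a nontrivial central projection, its range satisfies (a). Otherwise $C$ is a matrix algebra, and (d) holds.

In class (V), connectedness gives (e). In class (VI), every $h$ is scalar. Theorem A now concludes the proof. ∎

Only the infinite case of Section 6.4 is needed here, so Theorem B does not depend on the classification of finite simple groups.

## 8. Qubits

Let $d=2$, and let $Y$ be the second Pauli matrix. The *weight* of a basis vector of $(\mathbb C^2)^{\otimes k}$ is its number of ones.

**Theorem C.** *A set of gates on qubits is $n$-universal for no $n$ if and only if, in some orthonormal basis of $\mathbb C^2$ used on every qubit, all its gates lie in one and the same of the following families:*

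1. *gates having $|0\cdots0\rangle$ as an eigenvector;*
2. *gates conserving the weight modulo a fixed odd prime;*
3. *gates that conserve or reverse the parity of the weight;*
4. *real gates, up to a phase;*
5. *gates $g$ with $Y^{\otimes k}\,\bar g\,Y^{\otimes k}\in\mathbb Tg$;*
6. *monomial gates;*
7. *products of one-qubit gates and permutations of the qubits;*
8. *Clifford gates.*

*Proof.* Classes (I), (IV), (V) and (VI) are families 1, 6, 7 and 8. Families 2 and 3 lie in class (II), and families 4 and 5 lie in class (III).

Suppose $\mathcal S$ is in class (II). The unitaries satisfying the relation in (II) form a nontrivial closed subgroup of $PU(2)$, which contains an element of prime order $q$. So we may take $u=\mathrm{diag}(1,\zeta)$ with $\zeta$ of order $q$. In the relation $gu^{\otimes k}g^{-1}=c\,u^{\otimes k}$, traces give $c=1$ for odd $q$, and squaring gives $c=\pm1$ for $q=2$. These are families 2 and 3.

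In class (III), the unitary $J^2$ satisfies the relation in (II). So either we are in the previous case or $J^2=\pm1$. In a suitable basis, $J$ is then complex conjugation, or $Y$ times complex conjugation. These are families 4 and 5. ∎

The case of a single two-qubit Hamiltonian shows that obstructions of the kind listed in [CLMO] are the only ones that persist on every number of qubits.

**Corollary.** *A Hermitian operator $h$ on $\mathbb C^2\otimes\mathbb C^2$ is universal up to phases on some number of qubits if and only if none of the following holds:*

- *$h$ is a sum of one-qubit operators;*
- *$h$ has an eigenvector of the form $a\otimes a$;*
- *$h$ commutes with $u\otimes u$ for a nonscalar unitary $u$;*
- *$h$ is a scalar plus a purely imaginary matrix, in some orthonormal basis of $\mathbb C^2$ used on both qubits.*

*When none holds, $\mathfrak l_n=\mathfrak u(2^n)$ for large $n$ exactly when $\mathrm{tr}\,h\ne0$.*

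*Proof.* Apply Theorem B. Case (d) is impossible for $d=2$. In case (c), if $J^2$ is not scalar, then $J^2\otimes J^2$ commutes with $h$. If $J^2=1$, we obtain the last condition. If $J^2=-1$, conjugation by $J$ changes the sign of all three Pauli matrices, so $h$ has no two-qubit term. The assertion about the trace is immediate. ∎

These results concern universality on the whole space. We do not classify the gate sets inside the six classes. Some of them are universal on encoded subspaces; the case of the exchange interaction is governed by [Ma] (see also [HLM]).
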